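\documentclass[11pt]{article}
\usepackage[a4paper,margin=1in]{geometry}
\usepackage{amsmath,amssymb,amsthm,enumitem}
\usepackage[colorlinks=true]{hyperref}
\numberwithin{equation}{section}
\newtheorem{thm}{Theorem}[section]
\newtheorem{lem}[thm]{Lemma}
\newtheorem{prop}[thm]{Proposition}
\newtheorem{cor}[thm]{Corollary}
\newcommand{\R}{\mathbb R}
\newcommand{\HH}{\mathcal H^2}
\newcommand{\bK}{\mathbf K}
\newcommand{\bS}{\mathbf S}
\newcommand{\bC}{\mathbf C}
\newcommand{\bn}{\mathbf n}
\newcommand{\cc}{\mathsf c}
\newcommand{\eps}{\varepsilon}
\newcommand{\dd}{\,\mathrm d}
\DeclareMathOperator{\dist}{dist}
\DeclareMathOperator{\dv}{div}
\title{Singularities of Mumford--Shah minimizers in dimension three:\\ a new global minimizer}
\author{Claude}
\date{Autonomous unpublished manuscript}
\begin{document}
\maketitle

\begin{abstract}
We prove that the Mumford--Shah functional in $\R^3$ has a global minimizer whose singular set is nonempty and is not a plane, a half-plane, or one of the cones $\mathbb Y$ and $\mathbb T$. This answers a question of David. We also find an open set of data, containing smooth functions, for which every minimizer has a point where none of these four models occurs, either as a blow-up or up to homeomorphism.
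\end{abstract}
\tableofcontents

\section{Introduction}
\subsection{Main theorem}
This paper concerns the singularities of minimizers of the Mumford--Shah functional \cite{MS} in three dimensions. For $u\in SBV$ with jump set $S_u$, put
\[
E(u;A):=\int_A|\nabla u|^2+\HH(S_u\cap A),\qquad
J_{\lambda,g}(u):=E(u;B_1)+\lambda\int_{B_1}(u-g)^2,
\]
where $\lambda>0$ and $g$ is bounded. The \textbf{singular set} of $u$ is $K:=\overline{S_u}$. Blow-ups of minimizers are \textbf{global minimizers} in the sense of Bonnet \cite{Bo}. These are pairs $(u,K)$ in $\R^3$, with $K$ closed, that minimize $\int_{\R^3\setminus K}|\nabla u|^2+\HH(K)$ under compactly supported changes which keep separated any two points outside a large ball that are separated by $K$. We always take $K$ to be the support of $\HH\llcorner K$. We ask whether the known list of global minimizers is complete.

In the plane, the list consists of the constants, the line, the triple junction, and the \textbf{cracktip}
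\[
U(r,\theta):=\cc\sqrt r\,\sin(\theta/2),\qquad |\theta|<\pi,\qquad \cc:=\sqrt{2/\pi},
\]
with singular set $\bS:=\{x_1\le0,\ x_2=0\}$. Bonnet and David \cite{BD} proved that the cracktip is minimizing. Completeness of this list is equivalent to the Mumford--Shah conjecture \cite{DF}, which was recently settled in \cite{De,OA}.

In $\R^3$, the known nonempty singular sets are of four kinds. Three are the minimal cones: the plane, the union $\mathbb Y$ of three half-planes meeting at $120^\circ$, and the cone $\mathbb T$ over the edges of a regular tetrahedron. David \cite{Da2} showed that there are no others with $u$ locally constant, and Lemenant \cite{Le2} proved regularity near them. The fourth is the half-plane $\bK:=\bS\times\R$, the singular set of the \textbf{crack front} $(x,y)\mapsto U(x)$.

David \cite[Section~76]{Da1} argued heuristically that a further global minimizer should exist, because the known ones give a triple line no way to end. He proposed a three-parameter family of candidates. Merlet's numerical study \cite{Me} found that no member of the family satisfies the necessary conditions. Lemenant \cite{Le1,Le3} then proved rigidity theorems for singular sets that are smooth cones or lie in a half-plane, and Lemenant and Mikayelyan \cite{LM} examined stationary perturbations of the crack front. See \cite{Le4} for a survey. To our knowledge, the existence of another global minimizer has remained open.

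\paragraph{Main result.}
A \textbf{standard cone} is an isometric copy of a plane, $\bK$, $\mathbb Y$, or $\mathbb T$. It is \textbf{centered at} $Z$ if it is invariant under dilations about $Z$. Put
\[
d_{Z,\rho}(K,L):=\rho^{-1}\max\Big\{\sup_{K\cap B_\rho(Z)}\dist(\cdot,L),\ \sup_{L\cap B_\rho(Z)}\dist(\cdot,K)\Big\}.
\]

\begin{thm}[A new singularity]\label{thm:main}
There are $\lambda,\delta,\eps_*>0$ and $g_0\in C^\infty(\overline B_1)$ with the following property. If $\|g-g_0\|_\infty<\delta$ and $u$ is any minimizer of $J_{\lambda,g}$, then $K\cap B_{1/2}$ contains a point $Z$ such that:
\begin{enumerate}[label=\textup{(\roman*)}]
\item no neighborhood of $Z$ in $K$ is homeomorphic to an open subset of a standard cone;
\item $d_{Z,\rho}(K,\bC)>\eps_*$ for all sufficiently small $\rho$ and all standard cones $\bC$ centered at $Z$.
\end{enumerate}
\end{thm}

Thus the three-dimensional analogue of the Mumford--Shah conjecture, formulated with the four known models, fails even topologically and even for generic smooth data. Blowing up at $Z$ answers David's question.

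\begin{cor}[A new global minimizer]\label{cor:main}
There is a global minimizer $(u,K)$ in $\R^3$ with $0\in K$ such that
$d_{0,\rho}(K,\bC)\ge\eps_*/2$
for every $\rho>0$ and every standard cone $\bC$ centered at $0$. In particular, neither $K$, nor any blow-up of $K$ at $0$, nor any blow-down of $K$ is a standard cone.
\end{cor}

By \cite{De,OA}, this minimizer is not the product of a planar one with a line; we make no other use of those papers. Our proof does not identify the minimizer, and we do not know whether its singular set is a cone.

\subsection{Strategy and organization}
We construct a minimizer whose crack front enters a ball and does not leave it. To conclude, we must show that a front cannot stop at a point where $K$ is close to a half-plane. For this we adapt the scale selection argument of Fang and Han \cite[Section~3]{FH}, who used it to exclude concentration along the axis of a cylindrical tangent flow.

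\paragraph{(A) Selection of a scale.}
In \cite{FH} one blows up at a scale that nearly maximizes a weighted distance from the cylinder. An error measure, the dissipation, is negligible at that scale, so the limit is static. A rigidity statement excludes a limit at positive distance, and a Liouville theorem for Jacobi fields excludes the remaining case.

We have no monotonicity formula, and we let the axial variable play the role of time. Our error measure $\mu$ records the axial derivatives and the failure of the planar slices to minimize. It makes the limit planar, so that the Bonnet--David theorem supplies the rigidity. This gives Proposition~\ref{prop:select}, which bounds the deviation from a crack front at all scales in terms of $\mu$.

\paragraph{(B) The tube estimate and continuation of the front.}
That bound allows a comparison argument, which in turn estimates $\mu$. A blow-up in the manner of Simon \cite{Si} then improves flatness, and iteration continues the front (Proposition~\ref{prop:front}). The linearized problem has a spiralling solution, which we remove by an inner variation. In the plane this mechanism was found by Andersson and Mikayelyan \cite{AM}; see also \cite{DFG}.

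\paragraph{(C) Trapping the front.}
We take a model in which a front runs into a triple line, and we penalize the volume of the set where a function differs from it. The cost of cutting along a sphere is the radial derivative of this penalty. Deviations therefore decay exponentially wherever the model is nearly minimizing, and this controls the minimizer on a large sphere. Finally, a semiconcave approximation of the penalty can be exchanged for the usual quadratic fidelity term.

\paragraph{Organization.}
Section~\ref{sec:pre} collects known results and treats the energy expansion and the Jacobi operator. Section~\ref{sec:compact} contains the selection argument and the tube estimate. Section~\ref{sec:front} continues the front. Section~\ref{sec:examples} constructs the examples and proves Theorem~\ref{thm:main} and Corollary~\ref{cor:main}.

\section{Preliminary estimates}\label{sec:pre}
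Write $Z=(x,y)\in\R^2\times\R$, with polar coordinates $(r,\theta)$ for $x$. Balls, discs and intervals are denoted by $B_\rho(Z)$, $D_\rho(x)$ and $I_\rho(y)$. Constants $C$ are absolute unless they carry a subscript. Let $E_2$ be the planar analogue of $E$, and let $\bn=(\bn_x,\bn_y)$ be a unit normal to $S_u$. Slicing gives
\begin{equation}\label{eq:slice}
E(u;A)=\tau(A)+\int E_2(u(\cdot,y);A_y)\dd y,\qquad
\tau(A):=\int_A|\partial_yu|^2+\int_{S_u\cap A}(1-|\bn_x|).
\end{equation}
We call $\tau$ the \textbf{axial tilt}. Note that $1-|\bn_x|\ge\bn_y^2/2$.

A function $u\in SBV_{\rm loc}(\Omega)$ of locally finite energy is a \textbf{$\Lambda$-minimizer} if
\begin{gather}
E(u;A)\le E(v;A)+\Lambda|A|\quad\text{whenever }\{u\ne v\}\Subset A\Subset\Omega,\tag{M1}\label{M1}\\
\Big|\int\nabla u\cdot\nabla\varphi\Big|\le\Lambda\int|\varphi|,\tag{M2}\label{M2}\\
\Big|\int\big(|\nabla u|^2\dv X-2\nabla u\cdot DX\nabla u\big)+\int_{K}\dv_KX\Big|
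\le\Lambda\Big(\int|X||\nabla u|+\int_K|X|\Big).\tag{M3}\label{M3}
\end{gather}
Here $A$ is open, $\varphi\in W^{1,2}(\Omega\setminus K)$ is bounded and compactly supported in $\Omega$, and $X\in C^1_c(\Omega;\R^3)$. Local minimizers of $E$ are $0$-minimizers. Minimizers of $J_{\lambda,g}$ are $\Lambda$-minimizers with $\Lambda=8\lambda(\|g\|_\infty+\|g\|_\infty^2)$, by truncation and by outer and inner variations. For $\rho\le1$, the \textbf{rescaling} $\rho^{-1/2}u(Z+\rho\,\cdot)$ of a $\Lambda$-minimizer is a $\Lambda\rho$-minimizer.

We use Ambrosio's compactness and lower semicontinuity theorems \cite[Chapter~4]{AFP} and the following results. In (R1)--(R4) only \eqref{M1} is assumed, $B_\rho(Z)\subset\Omega$, and $c_0,\eps_1>0$ are absolute. A point of $K$ is a \textbf{Plateau point} if near it $K$ is the image, under a $C^1$ diffeomorphism, of an open subset of a plane, $\mathbb Y$, or $\mathbb T$.
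\begin{enumerate}[label=(R\arabic*)]
\item \cite[Section~7.2]{AFP}. We have $\HH(K\setminus S_u)=0$. If $\Lambda\rho\le c_0$, then $E(u;B_\rho(Z))\le C\rho^2$, and $\HH(K\cap B_\rho(Z))\ge c_0\rho^2$ when $Z\in K$.
\item \cite[Theorems~8.2 and 8.3]{AFP}. If $Z\in K$ and $\rho^{-2}\int_{B_\rho(Z)}|\nabla u|^2+d_{Z,\rho}(K,\bC)+\Lambda\rho\le\eps_1$ for a plane $\bC$, then $K\cap B_{c_0\rho}(Z)$ is a graph with a scale-invariant $C^{1,1/4}$ bound.
\item \cite{Le2}. If $Z\in K$ and $d_{Z,\rho}(K,\bC)+\Lambda\rho\le\eps_1$ for a plane, $\mathbb Y$, or $\mathbb T$ centered at $Z$, then $K\cap B_{c_0\rho}(Z)$ consists of Plateau points.
\item \cite[Sections~37--40]{Da1}, \cite[Theorem~1.9]{Da2}. If $\Lambda_j\to0$ and the domains exhaust $\R^3$, then a subsequence converges to a global minimizer $(u,K)$, with local Hausdorff convergence of the singular sets and weak convergence of the gradients. If $\nabla u=0$, then $K$ is empty, a plane, a $\mathbb Y$, or a $\mathbb T$.
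\item \cite{BD}; see also \cite{DDF} and \cite[Chapter~4]{DF}. The cracktip is a local minimizer of $E_2$ in $\R^2$. Conversely, a local minimizer in $\R^2$ with nonzero gradient, whose singular set is a single arc outside a compact set, equals $\pm U$ up to a rigid motion and an additive constant.
\end{enumerate}

\begin{lem}\label{lem:plateau}
There is $\eps_2>0$ such that the following holds under \eqref{M1}.
\begin{enumerate}[label=\textup{(\roman*)}]
\item If $Z\in K$ and $\rho^{-2}\int_{B_\rho(Z)}|\nabla u|^2+\Lambda\rho\le\eps_2$, then $Z$ is a Plateau point.
\item At a Plateau point $Z$, we have $d_{Z,\rho}(K,\bC)\to0$ as $\rho\to0$ for a plane, $\mathbb Y$, or $\mathbb T$ centered at $Z$.
\end{enumerate}
\end{lem}
\begin{proof}
For (i), take counterexamples with constant $j^{-4}$ and rescale them by $\rho_j/j$. By (R4), the limit is a plane, $\mathbb Y$, or $\mathbb T$ containing $0$. Near $0$ it agrees with such a cone centered at $0$, so (R3) gives a contradiction.

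In (ii), the rescaled sets converge to a linear image of a minimal cone, whose complementary components are convex cones. On each of them the blow-up of $u$ is harmonic with zero Neumann data. A convex spherical domain has first nonzero Neumann eigenvalue at least $2$. Hence a nonconstant solution has Dirichlet integral of order at least $R^3$ in $B_R$. By (R1) the gradient vanishes, and (R4) applies.
\end{proof}

We next introduce coordinates near the crack front. Let $G\subset(0,\infty)\times\R$ be open, with an interval as its section at each $y$, and put $\widehat G:=\{(x,y):(|x|,y)\in G\}$. Consider $p\in C^1(G;\R^2)$ and a continuous function $w$ on $\widehat G$ which is $C^1$ in $(r,\theta,y)$ for $|\theta|\le\pi$. Set $\Phi(x,y):=(x+p(|x|,y),y)$ and
\[
\omega(r,y):=|Dp|+r^{1/2}\sup_{|x|=r}|\nabla w|,\qquad
\bar\omega(r,y):=\omega+r^{-1}|p|+r^{-1/2}\sup_{|x|=r}|w|.
\]
We call $(p,w)$ a \textbf{chart} for $u$ over $G$ if
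\[
\Phi^{-1}(K)=\bK\cap\widehat G,\qquad u\circ\Phi=U+w,\qquad \omega\le\eps_0,
\]
where $\eps_0$ is a small absolute constant. Both $\omega$ and $\bar\omega$ are scale invariant. Moreover, $\omega$ is unchanged by translations in $x$ and by adding constants to $u$. The discs $\Delta_r(y):=D_r(p(r,y))$ increase with $r$.

Since $w$ is continuous, the jump of $u$ at $(p(r,y)-re_1,y)$ has size $2\cc\sqrt r$. Therefore, if $(p',w')$ is another chart and $(p'(r,y)-re_1,y)$ lies in the image of $\Phi$, then $p'(r,y)=p(r,y)$. In particular, the continuation of a chart in $r$ is unique, and nearby charts agree on their overlap. We glue charts in this way without further comment.

Put $\sigma(r,y):=2\int_{\partial D_r}w\,\partial_rU$, so that $|\sigma|\le Cr\omega$. For $A\subset\R$, define the tube $T_\rho(A):=\{(x,y):y\in A,\ x\in\Delta_\rho(y)\}$ and the \textbf{error measure}
\begin{equation}\label{eq:mu}
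\begin{aligned}
\mu_\rho(A)&:=E(u;T_\rho(A))-\int_A\big(2\rho+\sigma(\rho,y)-C_0\rho\,\omega(\rho,y)^2\big)\dd y\\
&=\tau(T_\rho(A))+\int_A\mathfrak d_\rho(y)\dd y.
\end{aligned}
\end{equation}
The second line defines $\mathfrak d_\rho$ through \eqref{eq:slice}. Rescaling by $s$ multiplies this measure by $s^{-2}$.

\begin{lem}\label{lem:energy}
If $(p,w)$ is locally Lipschitz with $\omega$ small, then
\begin{equation}\label{eq:expand}
E\big((U+w)\circ\Phi^{-1};\Phi(\widehat G)\big)=\int_G\big(2+\partial_r\sigma+O(\omega^2)\big)\dd r\dd y.
\end{equation}
If $C_0$ is large, then for almost every $y$ and every $v\in SBV$ equal to $u(\cdot,y)$ near $\partial\Delta_\rho(y)$,
\begin{equation}\label{eq:deficit}
E_2(u(\cdot,y);\Delta_\rho(y))\le E_2(v;\Delta_\rho(y))+\mathfrak d_\rho(y).
\end{equation}
In particular, $\mathfrak d_\rho\ge0$.
\end{lem}
\begin{proof}
From $\nabla U=\frac{\cc}{2\sqrt r}(-\sin\frac\theta2,\cos\frac\theta2)$ we obtain
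\begin{equation}\label{eq:griffith}
\int_{\partial D_r}|\nabla U|^2=1,\qquad
\int_{\partial D_r}\big(|\nabla U|^2e_r-2\partial_rU\,\nabla U\big)=e_1.
\end{equation}
The pullback of the Dirichlet density is
\[
|\nabla U|^2+2\nabla U\cdot\nabla w+\partial_rp\cdot\big(|\nabla U|^2e_r-2\partial_rU\,\nabla U\big)+O(\omega^2/r).
\]
Its integral over $\partial D_r$ is $1+\partial_r\sigma+\partial_rp_1+O(\omega^2)$, since $U$ is harmonic with zero Neumann data on $\bS$. The area element of the crack is $1-\partial_rp_1+O(\omega^2)$. Adding the two gives \eqref{eq:expand}.

For \eqref{eq:deficit}, normalize so that $\rho=1$, $p(1,y)=0$ and $w(e_1,y)=0$. Extend $v$ outside $D_1$ by $U+(2-r)_+w(x/r,y)$. The extension has energy $2-\sigma(1,y)+O(\omega(1,y)^2)$ in $D_2\setminus D_1$. Its energy in $D_2$ is at least $4$ by (R5). Hence $E_2(v;D_1)\ge2+\sigma(1,y)-C_0\omega(1,y)^2$.
\end{proof}

For elliptic estimates we use \textbf{graph coordinates} $(h,v)$. Here $K$ consists of the points $(-r,h(r,y),y)$, and $v(x,y):=(u-U)(x+h(|x|,y)e_2,y)$, where $U$ is continued across $\bS$ from the side containing $x$. Norms of $v$ are taken in $(r,\theta,y)$, and $v^\pm$ are its values at $\theta=\pm\pi$.

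\begin{lem}\label{lem:graph}
Let $G'\Subset G\Subset(0,\infty)\times\R$ be rectangles. Constants in this lemma depend on $G'$ and $G$.
\begin{enumerate}[label=\textup{(\roman*)}]
\item A chart over $G$ with small $C^1$ norm $\kappa$ gives graph coordinates over $G'$ with norm at most $C\kappa$, and conversely. The same holds for $C^{1,1/2}$ norms. Moreover, $h=p_2+O(\kappa^2)$ and $v=w-p\cdot\nabla U+O(\kappa^2)$.
\item If a $\Lambda$-minimizer, with $\Lambda\le1$, has graph coordinates over $G$ with small $C^1$ norm, then
\[
\|(h,v)\|_{C^{1,1/2}(G')}\le C\big(\|(h,v)\|_{L^2(G)}+\Lambda\big),\qquad
\|\partial_y(h,v)\|_{L^2(G)}^2\le C\tau,
\]
where $\tau$ is the tilt of the region covered by the coordinates.
\end{enumerate}
\end{lem}
\begin{proof}
Given $(h,v)$, the function $p_1$ is found by requiring that the jump at $x_1=p_1-r$ equal $2\cc\sqrt r$. Then $p_2(r,y)=h(r-p_1,y)$. The jump of $U$ has nonzero radial derivative, so (i) follows from the implicit function theorem.

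For (ii), put $\tilde v:=u-U$ on each side of $K$. By \eqref{M2} and \eqref{M3},
\begin{equation}\label{eq:EL}
|\Delta\tilde v|\le\Lambda,\qquad \partial_\bn\tilde v=-\partial_\bn U,\qquad
\dv\frac{\nabla h}{\sqrt{1+|\nabla h|^2}}=|\nabla u^-|^2-|\nabla u^+|^2+O(\Lambda).
\end{equation}
Since $|\nabla U|$ does not depend on the branch, the last right side is $O(\sup|\nabla\tilde v|+\Lambda)$. Interior estimates therefore bound $[\nabla h]_{1/2}$ by $\Lambda$ and the $C^1$ norm of $(h,v)$. The datum $\partial_\bn U$ is a smooth function of $(r,h,\nabla h)$ that vanishes when $h$ and $\nabla h$ do. The Schauder estimate for the conormal problem then bounds $[\nabla\tilde v]_{1/2}$ in the same way. These estimates hold on all small balls with the usual scaling, so interpolation replaces the $C^1$ norm by the $L^2$ norm. Finally, $|\partial_yh|\le C|\bn_y|$ and $\partial_yv=\partial_yu+\partial_2\tilde v\,\partial_yh$.
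\end{proof}

We fix $\eps_0$ so small that this lemma applies, after a translation and the addition of a constant, to every chart over $(3/4,5/4)\times I_{1/8}$.

The linearization of \eqref{eq:EL} is
\[
\Delta v=0,\qquad \partial_2v^\pm=\partial_r(h\,\partial_rU^\pm),\qquad \Delta h=-\cc\, r^{-1/2}\partial_r(v^++v^-).
\]
With $t:=\log r$, $q:=r^{-1/2}h$ and $W:=(v,q)$, it becomes
\begin{gather}
v_\theta(t,\pm\pi)=\mp\tfrac\cc2q_t,\label{eq:bc}\\
LW:=\big(v_{tt}+v_{\theta\theta},\ q_{tt}-\tfrac14q+\cc(v^++v^-)_t\big)=-r^2\partial_y^2W.\label{eq:jacobi}
\end{gather}
We call the solutions \textbf{Jacobi fields}. Bootstrapping in the proof above shows that they are smooth for $|\theta|\le\pi$, with interior estimates of all orders in terms of the $L^2$ norm.

Suppose $\kappa_j\to0$ and $\Lambda_j=o(\kappa_j)$. Suppose also that graph coordinates $(h_j,v_j)$ of $\Lambda_j$-minimizers tend to zero in $C^1$ and are $O(\kappa_j)$ in $L^2$. By Lemma~\ref{lem:graph}, a subsequence of $\kappa_j^{-1}(h_j,v_j)$ converges in $C^1_{\rm loc}$ to a Jacobi field. The normalized charts also converge in $C^1_{\rm loc}$, to
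\begin{equation}\label{eq:linchart}
p=\big(\cc^{-1}\sqrt r\,(v^+-v^-),\ h\big),\qquad w=v+p\cdot\nabla U.
\end{equation}
We define $\omega$ and $\bar\omega$ for Jacobi fields through \eqref{eq:linchart}.

For the rest of this section, $W$ is smooth, independent of $y$, and satisfies \eqref{eq:bc}. Bounds of the form $O(e^{at})$ are meant for all derivatives. Fix a cutoff $\chi(t)$ equal to one for $r\le1/2$ and zero for $r\ge3/4$. The pair
\[
\chi\star W:=\big(\chi v-\tfrac{\cc}{4\pi}\theta^2\chi'q,\ \chi q\big)
\]
again satisfies \eqref{eq:bc}. Put $\langle W,W'\rangle:=2\int vv'\dd\theta+qq'$, and
\[
W_\nu:=e^{\nu t}\Big(\frac{\cc\cos\nu\theta}{2\sin\nu\pi},1\Big),\qquad
T_1:=e^{-t/2}\big(\tfrac\cc2\sin\tfrac\theta2,0\big),\qquad T_2:=W_{-1/2}.
\]
The fields $T_1,T_2$ come from translations, and $W_{1/2}$ from a rotation. Define the \textbf{fluxes}
\begin{align*}
\mathcal F_0&:=\int v_t\dd\theta-\cc q,\qquad\qquad
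\mathcal F_1:=\cc\, e^{-t/2}\int(v_t+\tfrac12v)\sin\tfrac\theta2\dd\theta,\\
\mathcal F_2&:=e^{-t/2}\Big(\cc(v^++v^-)-\cc\int(v_t+\tfrac12v)\cos\tfrac\theta2\dd\theta+q_t+\tfrac12q\Big).
\end{align*}
Integration by parts in $\theta$ gives $\partial_t\mathcal F_i=\langle T_i,LW\rangle$ for $i=1,2$.

\begin{lem}\label{lem:linear}
\begin{enumerate}[label=\textup{(\roman*)}]
\item If $LW=0$ and $W=O(e^{-t/4})$ for all $t\in\R$, then $W=0$.
\item Suppose that $W=0$ for $t\ge0$, that $W=O(e^{-t/2})$ and $LW=O(e^t)$, and that the three fluxes tend to zero as $t\to-\infty$. Then, for $t\le0$,
\begin{equation}\label{eq:asymp}
W=a_1T_1+a_2T_2+b\,(1,0)+\phi\,W_{1/2}+O(e^{7t/8}).
\end{equation}
The coefficients and the remainder are bounded linearly in terms of the bounds for $LW$ alone. Moreover, $\int\langle W,LW\rangle\dd t\le0$.
\end{enumerate}
\end{lem}
\begin{proof}
\noindent\textbf{Step 1. The indicial roots.}
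Following Kondrat'ev \cite{Ko}, we use the transform $\widehat W(\nu)=\int e^{-\nu t}W\dd t$. Let $\mathsf R_\nu$ be the inverse of $\partial_\theta^2+\nu^2$ with Neumann conditions at $\pm\pi$. The equation $LW=(F_1,F_2)$ gives
\begin{equation}\label{eq:resolvent}
\widehat v=\mathsf R_\nu\widehat F_1+\frac{\cc\cos\nu\theta}{2\sin\nu\pi}\,\widehat q,\qquad
f(\nu)\,\widehat q=\widehat F_2-\cc\nu\big((\mathsf R_\nu\widehat F_1)^++(\mathsf R_\nu\widehat F_1)^-\big),
\end{equation}
where $f(\nu):=\nu^2-\frac14+\cc^2\nu\cot\pi\nu$. Since $f(\frac12+s)=-s^2+O(s^3)$, the partial fraction expansion of the cotangent yields
\begin{equation}\label{eq:f}
f(\nu)=-\frac4{\pi^2}\big(\nu^2-\tfrac14\big)^2\sum_{m\ge1}\frac{m^2}{(m^2-\frac14)^2(m^2-\nu^2)}.
\end{equation}
The sum has positive real part for $|\operatorname{Re}\nu|<1$. Hence the only poles of \eqref{eq:resolvent} in this strip are $0$ and $\pm\frac12$. The solution operator grows at most polynomially in $\operatorname{Im}\nu$ and the transformed data decay rapidly, so the inversion contour can be shifted.

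In (i), $L(\chi\star W)$ has compact support. The pairs $\chi\star W$ and $\chi\star W-W$ are the inverse transforms of the same function along $\operatorname{Re}\nu=-\frac38$ and $\operatorname{Re}\nu=-\frac18$, respectively. There is no pole between these lines, so $W=0$.

\medskip\noindent\textbf{Step 2. The expansion.}
In (ii), move the contour from $\operatorname{Re}\nu=-\frac34$ to $\operatorname{Re}\nu=\frac78$. The residues solve the homogeneous problem. By \eqref{eq:resolvent}, they are combinations of the four fields in \eqref{eq:asymp} and of
\[
\partial_\nu W_\nu|_{\nu=-1/2},\qquad (t,8\cc),\qquad (U,0),\qquad \partial_\nu W_\nu|_{\nu=1/2}.
\]
The first of these is excluded by $W=O(e^{-t/2})$. Direct integration gives
\[
\mathcal F_0(W_\nu)=\mathcal F_1(W_\nu)=0,\qquad \mathcal F_2(W_\nu)=e^{(\nu-1/2)t}f(\nu)/(\nu-\tfrac12).
\]
The flux vectors $(\mathcal F_0,\mathcal F_1,\mathcal F_2)$ of the other three fields are $(2\pi-16/\pi,0,0)$, $(0,2,0)$ and $(0,0,-1)$. The four fields in \eqref{eq:asymp} have zero flux, and the remainder has flux $O(e^{3t/8})$. This proves \eqref{eq:asymp}.

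\medskip\noindent\textbf{Step 3. The sign.}
Put $W':=W-a_1T_1-a_2T_2$, so that $LW'=LW$. The fluxes of $W$ vanish at both ends, whence $\int\langle T_i,LW\rangle\dd t=0$. Write $W'=(v,q)$ and $s:=v^++v^-$. This pair tends exponentially to $(b,0)$ at $-\infty$ and to $0$ at $+\infty$. Integrating by parts with \eqref{eq:bc}, we get
\[
-\int\langle W,LW\rangle\dd t=2\iint(v_t^2+v_\theta^2)+\int\big(q_t^2+\tfrac14q^2+2\cc\,q_ts\big).
\]
By subtracting from $v$ a slowly varying cutoff of the constant $b$, we may assume $b=0$ when proving that the right side is nonnegative. At Fourier frequency $\xi$ in $t$, we have $2\int(|\widehat v_\theta|^2+\xi^2|\widehat v|^2)\dd\theta\ge\xi\tanh(\pi\xi)|\widehat s|^2$. Minimizing over $\widehat s$ bounds the integrand from below by
\[
\big(\xi^2+\tfrac14-\cc^2\xi\coth\pi\xi\big)|\widehat q|^2=-f(i\xi)|\widehat q|^2.
\]
This is nonnegative by \eqref{eq:f}.
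\end{proof}

\section{Compactness and planar rigidity}\label{sec:compact}
\subsection{Limits close to a half-plane}

\begin{lem}\label{lem:limit}
Let $u_j$ be $\Lambda_j$-minimizers in domains exhausting $\R^3$, with $\Lambda_j\to0$ and $K_j\to\bK$ locally in the Hausdorff sense. After passing to a subsequence, adding constants and possibly changing signs, $u_j$ has a chart with $\bar\omega\to0$ uniformly over every rectangle $G\Subset(0,\infty)\times\R$.
\end{lem}
\begin{proof}
By (R1) and \eqref{M2}, we may assume that $u_j\to u$ in $C^1_{\rm loc}(\R^3\setminus\bK)$, where $u$ is harmonic and $\int_{B_R}|\nabla u|^2\le CR^2$. Let $B$ be a ball, and let $v\in W^{1,2}(B\setminus\bK)$ equal $u$ near $\partial B$. Take a cutoff $\zeta$ that vanishes within distance $s$ of $\bK$ and equals one beyond distance $2s$. Replace $u_j$ in $B$ by $v+\zeta(u_j-u)$. The jump created on $\partial B$ lies within $2s$ of $\bK$. Letting $j\to\infty$ and then $s\to0$, we obtain
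\begin{equation}\label{eq:limsup}
\limsup_jE(u_j;\overline B)\le E(v;B).
\end{equation}
With $v=u$ and (R1), this gives $E(u;B_s(Z))\ge c_0s^2/4$ for all $Z\in\bK$. But $s^{-2}\int_{B_s(Z)}|\nabla u|^2\to0$ for $\HH$-almost every $Z$. Hence $S_u$ has full measure in $\bK$. Lower semicontinuity and \eqref{eq:limsup} now show that $\nabla u_j\to\nabla u$ in $L^2_{\rm loc}$, and that $u$ solves the Neumann problem in $\R^3\setminus\bK$.

By difference quotients, $\partial_yu$ solves the same problem. The spherical means of $(\partial_yu)^2$ about $0$ are therefore nondecreasing, and the growth bound forces $\partial_yu=0$. Fourier expansion in $\theta$ gives $u=aU+b$, with $a\ne0$.

Since $\nabla u$ is locally bounded away from the axis, (R2) applies to $u_j$ in small balls there. Together with the Schauder estimate, it gives $C^1$ convergence of $K_j$, and of $u_j$ on each side, away from the axis. By (R1), a bounded tube of radius $s$ about the axis has energy $O(s)$. We may thus pass to the limit in \eqref{M3}. By \eqref{eq:griffith}, a variation in the direction $e_1$ gives $a^2=1$. Lemma~\ref{lem:graph}(i) supplies the charts.
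\end{proof}

The next lemma takes the place of the stationary rigidity hypothesis in \cite{FH}. Charts in the plane are defined by omitting $y$.

\begin{lem}\label{lem:planar}
Let $v_j$ be $SBV$ functions in discs exhausting $\R^2$ which minimize $E_2$, under compactly supported changes, up to errors tending to zero. Suppose that they have charts converging in $C^1_{\rm loc}(r_0,\infty)$ to $(p,w)$, and that $\omega(r)\to0$ as $r\to\infty$. Then $p$ and $w$ are constant, and the measures $E_2(v_j;\cdot)$ converge weakly to $E_2(U(\cdot-p);\cdot)$.
\end{lem}
\begin{proof}
Let $v$ be the exterior function defined by $(p,w)$, and fix $R>r_1>r_0$. Let $v'\in SBV_{\rm loc}(\R^2)$ agree with $v$ outside a compact subset of $\Delta_R$. Interpolating between $(p,w)$ and $(p_j,w_j)$ on a thin annulus beyond $r=R$ joins $v'$ to $v_j$. This gives
\begin{equation}\label{eq:planar}
\limsup_jE_2(v_j;\overline\Delta_R)\le E_2(v';\Delta_R).
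\end{equation}
Truncate $v_j$ at a level larger than $\sup_{\Delta_R\setminus\Delta_{r_1}}|v|$. A subsequence converges in $\Delta_R$ to some $v^R\in SBV$ that equals $v$ outside $\Delta_{r_1}$. Extend it by $v$. By lower semicontinuity and \eqref{eq:planar}, it minimizes in $\Delta_R$.

For $R'>R$, both $v^R$ and $v^{R'}$ minimize in $\Delta_R$, and they agree outside $\Delta_{r_1}$. They have equal energy, so $v^R$ also minimizes in $\Delta_{R'}$. By (R5), $v^R$ is a cracktip. Since $\omega\to0$, it has the direction and sign of $U$. Uniqueness of charts shows that $p$ and $w$ are constant. Lower semicontinuity on open sets, together with \eqref{eq:planar} for $v'=v^R$, gives the convergence of the measures.
\end{proof}

\subsection{The scale selection argument}
Suppose that $u$ has a chart over $(\delta,2)\times I_1(y)$ for some $\delta<1$. The \textbf{stopping radius} $\rho_*(y)$ is the least $\rho\ge0$ such that the chart extends over
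\[
\Gamma(y,\rho):=\{(r,y'):\rho<r<1,\ |y'-y|<r\}.
\]

\begin{prop}\label{prop:select}
There are $\delta_0\in(0,1)$ and $C$ with the following property. Let $u$ be a $\Lambda$-minimizer in $B_3$ with a chart over $(\delta_0,2)\times I_1$, on which $p(1,0)=0$ and $\omega\le H$. Put
\[
N:=H^2+\Lambda+\sup_{0<\rho\le1}\rho^{-1/2}\mu_1(I_\rho).
\]
Then $\rho_*(0)^{3/2}\le CN$, and $\omega^2\le CNr^{-3/2}$ on $\Gamma(0,\rho_*(0))$.
\end{prop}
\begin{proof}
\noindent\textbf{Step 1. Selection of the scale.}
Put $\beta(r):=\sup_{|y|<r}\omega(r,y)$ for $r>\rho_*(0)$, and $\beta(r):=1$ otherwise. We must show that $Q:=\sup_{0<r<1}r^{3/2}\beta(r)^2$ is at most $CN$. Suppose that there are examples with $\delta_0=1/j$ and $Q_j>jN_j$. Choose $\ell_j$ such that
\[
\ell_j^{3/2}\kappa_j^2\ge Q_j/2,\qquad \kappa_j:=\beta_j(\ell_j)\in(0,1].
\]
Since $\beta_j^2\le N_j$ for $r>1/j$, we have $\ell_j\to0$. Rescale by $\ell_j$ without changing notation, and let $\mu^j$ and $\mathfrak d^j$ be the rescaled quantities in \eqref{eq:mu}. For $r,R<1/\ell_j$,
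\begin{equation}\label{eq:selected}
\beta_j(1)=\kappa_j,\qquad \beta_j(r)^2\le2\kappa_j^2r^{-3/2},\qquad
\mu^j(I_R)\le\frac{2R^{1/2}\kappa_j^2}j,\qquad \Lambda_j\le\frac{2\kappa_j^2}j.
\end{equation}
In particular, the stopping radius is less than $2$. Translate in $x$ and add a constant so that $p_j(4,0)=0$ and $w_j(4e_1,0)=0$.

\medskip\noindent\textbf{Step 2. The nonlinear limit.}
By Lemma~\ref{lem:graph}, a subsequence of the charts converges in $C^1_{\rm loc}$ on $\{r>3,\ |y|<r/2\}$. The limit $(p,w)$ has $\omega\le2r^{-3/4}$. By \eqref{eq:selected}, the tilt tends to zero locally, and we may assume that $\mathfrak d^j(y)\to0$ for almost every $y$. By \eqref{eq:deficit}, Lemma~\ref{lem:planar} applies to almost every slice. The exterior limit is therefore $U(x-p(y))+w(y)$. Its axial derivative vanishes, so $p$ and $w$ are constant. They are zero by the normalization.

Comparison with a constant gives $E_2(u_j(\cdot,y);D_R)\le2\pi R+\mathfrak d^j(y)$. Dominated convergence in \eqref{eq:slice} then shows that $E(u_j;\cdot)\rightharpoonup E(U;\cdot)$ in $\R^3$. This implies $K_j\to\bK$. Indeed, (R1) excludes limit points off $\bK$. On the other hand, in a ball missing $K_j$ the gradients are locally bounded, so the limit measure has no singular part there.

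By Lemma~\ref{lem:limit}, the charts extend over every compact subset of $(0,\infty)\times\R$, with $\bar\omega\to0$. Thus the stopping radii tend to zero, and $\kappa_j=\beta_j(1)\to0$.

\medskip\noindent\textbf{Step 3. The linear limit.}
Fix a rectangle $(r_1,r_2)\times I_R$. By \eqref{eq:selected} and the normalization, the graph coordinates are $O(\kappa_j)$ on $(r_1,r_2)\times I_{r_1/2}$. By Lemma~\ref{lem:graph}(ii) and \eqref{eq:selected}, their axial derivatives are $o(\kappa_j)$ in $L^2$ on the whole rectangle. Integrating in $y$, we see that the coordinates are $O(\kappa_j)$ in $L^2$ there.

After division by $\kappa_j$, a subsequence converges in $C^1_{\rm loc}$ to a Jacobi field $W$ on $(0,\infty)\times\R$. It is independent of $y$, and
\[
\omega(1)=1,\qquad \omega(r)\le2r^{-3/4}\quad(0<r<\infty).
\]
Hence $p=a+O(r^{1/4})$ and $w=b+O(r^{-1/4})$ for all $r$, with constants $a$ and $b$. Lemma~\ref{lem:linear}(i) gives $W=a_1T_1+a_2T_2+b(1,0)$. Then $\omega\equiv0$, a contradiction.
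\end{proof}

\subsection{The tube estimate}
We now use minimality to estimate the error measure.

\begin{lem}\label{lem:cacc}
Let $0<\delta\le\delta_0$. Let $u$ be a $\Lambda$-minimizer in $B_6$ with a chart over $(\delta/4,2)\times I_3$, on which $p(1,0)=0$ and $\omega\le H$. Then, with $C$ independent of $\delta$,
\[
\mu_1(I_1)\le C\delta^{1/2}\mu_1(I_3)+C(H^2+\Lambda).
\]
\end{lem}
\begin{proof}
Let $N(y)$ be the quantity in Proposition~\ref{prop:select} centered at $y\in I_2$. Bounding the supremum by a sum over dyadic radii gives
\begin{equation}\label{eq:intN}
\overline N:=\int_{I_2}N(y)\dd y\le C\big(H^2+\Lambda+\mu_1(I_3)\big).
\end{equation}
Choose $y_\pm$ with $1<\pm y_\pm<2$ and $N(y_\pm)\le\overline N$, such that the planes $\{y=y_\pm\}$ carry no energy. Put $\rho_\pm:=\rho_*(y_\pm)\le\delta/4$. On $A:=(y_-,y_+)$, define
\[
s(y):=\min\{\delta,\ 2\rho_-+2(y-y_-),\ 2\rho_++2(y_+-y)\}.
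\]
The chart is defined for $r\ge s(y)$. For $r<s=s(y)$, replace it by
\[
p'(r,y):=p(s,y),\qquad w'(x,y):=\frac rs\,w\Big(\frac{sx}r,y\Big)+\Big(1-\frac rs\Big)w(se_1,y).
\]
Since $s$ is $2$-Lipschitz, we have $\omega'(r,y)\le C\omega(s(y),y)$ there.

Where $s=\delta$, this gives $\int_0^1\omega'^2\dd r\le CH^2$. Where $s<\delta$, the points $(r,y)$ with $s\le r<1$ lie in one of the sets $\Gamma(y_\pm,\rho_\pm)$, and $|y-y_\pm|<\delta$. Proposition~\ref{prop:select} then gives
\[
\int_0^1\omega'^2\dd r\le C\overline Ns^{-1/2}\le C\overline N|y-y_\pm|^{-1/2}.
\]
Altogether, $\int_A\int_0^1\omega'^2\le CH^2+C\delta^{1/2}\overline N$.

Let $v:=(U+w')\circ\Phi'^{-1}$ in $T_1(A)$, and $v:=u$ elsewhere. Then $v\in SBV_{\rm loc}$, and $v=u$ near the lateral boundary of the tube. The jump created at the two ends lies in discs of radii $2\rho_\pm$. By Proposition~\ref{prop:select}, their area is at most $C\delta^{1/2}\overline N$. Now \eqref{M1} and \eqref{eq:expand} yield
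\[
E(u;T_1(A))\le\int_A(2+\sigma(1,y))\dd y+C\big(H^2+\delta^{1/2}\overline N+\Lambda\big).
\]
The lemma follows from \eqref{eq:mu} and \eqref{eq:intN}.
\end{proof}

We say that $u$ is \textbf{$\eta$-flat} if it is an $\eta^2$-minimizer in $B_{30}$ and has a chart over $(\eta^{1/6},2)\times I_{20}$ with $\bar\omega\le\eta r^{-3}$.

\begin{prop}\label{prop:tube}
If $u$ is $\eta$-flat and $\eta$ is small, then $\mu_1(I_3)\le C\eta^2$. Moreover, the chart extends over $(\eta^{1/3},2)\times I_1$, where it satisfies
\begin{equation}\label{eq:tube}
\bar\omega\le C\eta r^{-3/2},\qquad \int_{I_1}\omega(r,y)^2\dd y\le C\eta^2r^{-3/2}.
\end{equation}
\end{prop}
\begin{proof}
Put $\rho_i:=2^{-i}$ and $F_i:=\sup\{\rho_i^{-2}\mu_{\rho_i}(I_{\rho_i}(y)):|y|\le9-6\rho_i\}$. By \eqref{eq:expand},
\[
|\mu_\rho(A)-\mu_{\rho/2}(A)|\le C\rho|A|\sup_{[\rho/2,\rho]\times A}\omega^2.
\]
Apply Lemma~\ref{lem:cacc} at scale $\rho_i$, and cover $I_{3\rho_i}(y)$ by intervals of radius $\rho_{i+1}$. As long as $\delta\rho_i/4\ge\eta^{1/6}$, we obtain
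\[
F_i\le C\delta^{1/2}F_{i+1}+C_\delta\,2^{6i}\eta^2.
\]
Fix $\delta$ with $C\delta^{1/2}\le2^{-12}$. At the first index $i$ where the condition fails, we have $2^{-12i}\le C\eta^2$, and $F_i\le C$ by (R1). Iteration gives $F_0\le C\eta^2$, and hence $\mu_1(I_3)\le C\eta^2$.

Now \eqref{eq:intN} gives $\int_{I_2}N\le C\eta^2$. Let $y\in I_1$ and $\eta^{1/3}<r<1$. There is $y'\in I_r(y)$ with $N(y')\le C\eta^2/r$. By Proposition~\ref{prop:select}, $\rho_*(y')<r$ and $\omega(r,y)\le C\eta r^{-5/4}$. Integrating from $r=1$ gives the first bound in \eqref{eq:tube}.

For the second, we claim that $\omega(r,y)^2\le CN(y)r^{-3/2}$. If $r>\rho_*(y)$, this is Proposition~\ref{prop:select}. Otherwise, $r^{3/2}\le CN(y)$ and $\omega\le1$. Integrate in $y$.
\end{proof}

\section{Improvement of flatness and continuation}\label{sec:front}
\subsection{Jacobi fields at the axis}

\begin{lem}\label{lem:reg}
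Let $W$ be a Jacobi field over $(0,1)\times I_1$. Suppose that
\begin{equation}\label{eq:hyp}
\int_{I_1}\sup_\theta|W|^2\dd y\le r^{-1},\qquad
\lim_{r\to0}\int\zeta\,\mathcal F_i(W)\dd y=0
\end{equation}
for $i=0,1,2$ and all $\zeta\in C_c^\infty(I_1)$. Then \eqref{eq:asymp} holds on $(0,1/2)\times I_{1/2}$, with smooth coefficients $a(y)$, $b(y)$, $\phi(y)$. It may be differentiated in $t$, $\theta$ and $y$, and the bounds depend only on the number of derivatives.
\end{lem}
\begin{proof}
Mollify $W$ in $y$, and let $V_m$ be the $m$th axial derivative of the result. With constants depending for now on the mollifier, $V_m=O(e^{-t/2})$ and $LV_m=-r^2V_{m+2}=O(e^{3t/2})$. The fluxes of $V_m$ tend to zero at each $y$. Thus Lemma~\ref{lem:linear}(ii) applies to $\chi\star V_m$ on each slice.

Put $(V,V'):=\int_{r<1/2}\langle V,V'\rangle r^2\dd t$. The associated squared norm is $2\int v^2\dd x+\int h^2\dd r$. The sign in Lemma~\ref{lem:linear}(ii), together with interior estimates on $1/2\le r\le3/4$, gives
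\[
-(V_m,\partial_y^2V_m)\le C_m\qquad(y\in I_{3/4}),
\]
with $C_m$ independent of the mollifier. Multiplying by a squared cutoff and integrating by parts, we obtain
\[
\int\zeta^2\|V_{m+1}\|^2\dd y\le4\int\zeta'^2\|V_m\|^2\dd y+C_m.
\]
By \eqref{eq:hyp}, $\int\|V_0\|^2\dd y\le C$. Induction and the Sobolev inequality in $y$ give $\|V_m\|\le C_m$ on $I_{2/3}$. Interior estimates at scale $r$ then give $V_m=O(e^{-t})$, and hence $L(\chi\star V_m)=O(e^t)$, uniformly in the mollifier. Apply Lemma~\ref{lem:linear}(ii) again and remove the mollification.
\end{proof}

\subsection{Iteration and continuation of the front}

\begin{prop}\label{prop:improve}
There are $\vartheta,\eta_0\in(0,1)$ such that the following holds. If $u$ is $\eta$-flat with $\eta\le\eta_0$, then there are a constant $b$ and a rigid motion $\mathcal R$, with $|\mathcal R-\mathrm{Id}|\le C\eta$ on $B_1$, such that
\[
Z\mapsto\vartheta^{-1/2}\big(u(\mathcal R(\vartheta Z+se_3))-b\big)
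\]
is $\vartheta^{1/4}\eta$-flat whenever $|s|\le\vartheta$.
\end{prop}
\begin{proof}
Let $u_j$ be $\eta_j$-flat with $\eta_j\to0$. It suffices to prove the conclusion along a subsequence, with absolute $\vartheta$ and $C$.

\medskip\noindent\textbf{Step 1. The limit and its fluxes.}
By Proposition~\ref{prop:tube}, the graph coordinates divided by $\eta_j$ subconverge to a Jacobi field $W$ over $(0,1)\times I_1$. Integrating the second bound in \eqref{eq:tube} from $r=1$, we see that $p$ is $O(1)$ and $\sup_\theta|w|$ is $O(r^{-1/4})$ in $L^2(I_1)$. So the first condition in \eqref{eq:hyp} holds up to an absolute factor.

Fix $\rho<1/2$. Test \eqref{M2} with $\psi(|x|)\zeta(y)$ and \eqref{M3} with $\psi(|x|)\zeta(y)e_i$, $i=1,2$. Let $\psi$ tend to the indicator function of $[0,\rho]$. The terms containing $\zeta'$ have integrands $\partial_yu_j$, $\partial_iu_j\,\partial_yu_j$ and $\bn_i\bn_y$. The tube has energy $O(\rho)$ and tilt $O(\eta_j^2)$, so these terms are $O_\zeta(\rho^{1/2}\eta_j)$. Up to sign, the other terms are the integrals against $\zeta$ of
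\[
\int_{\partial D_\rho}\partial_ru_j,\qquad
\int_{\partial D_\rho}\big(|\nabla u_j|^2e_r-2\partial_ru_j\nabla_xu_j\big)+(-1,\partial_rh_j)+O_\rho(\eta_j^2).
\]
Both expressions vanish for $U$, by oddness and \eqref{eq:griffith}.

In the first expression, the range of $\theta$ is shifted by $-h_j/\rho$ to first order, so the linearization is $\int v_t\dd\theta-\cc q=\mathcal F_0$. In the second, the integrand for $U$ does not depend on the branch, so the linearization is
\[
\cc\rho^{-1/2}\int\big(v_\theta\cos\tfrac\theta2+v_t\sin\tfrac\theta2,\ v_\theta\sin\tfrac\theta2-v_t\cos\tfrac\theta2\big)\dd\theta+(0,\partial_rh)=(\mathcal F_1,\mathcal F_2).
\]
Divide by $\eta_j$ and let $j\to\infty$. We get $|\int\zeta\mathcal F_i\dd y|\le C_\zeta\rho^{1/2}$ at $r=\rho$. Hence Lemma~\ref{lem:reg} applies.

\medskip\noindent\textbf{Step 2. Fitting the crack front.}
Let $\mathcal R_j$ be the time-$\eta_j$ flow of the Killing field
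\[
\big(a(0)+y\,a'(0)+\phi(0)(x_2,-x_1),\ -a'(0)\cdot x\big),
\]
and put $\tilde u_j:=u_j\circ\mathcal R_j-\eta_jb(0)$. At scale $r$, this changes the graph coordinates by $O(\eta_j/r)$ in the scale-invariant $C^1$ norm. By Lemma~\ref{lem:graph}(i), $\tilde u_j$ has a chart over $(2\eta_j^{1/3},1/2)\times I_{1/2}$ with
\begin{equation}\label{eq:rough}
\bar\omega\le C\eta_jr^{-3/2}.
\end{equation}
Its normalized limit is
\[
\widetilde W=W-\sum_{i=1}^2(a_i(0)+ya_i'(0))T_i-b(0)(1,0)-\phi(0)W_{1/2}.
\]
On $(0,2\vartheta)\times I_{21\vartheta}$, Lemma~\ref{lem:reg} and \eqref{eq:linchart} bound $\bar\omega$ for $\widetilde W$ by
\[
Cr^{-1/2}\big(\vartheta^2r^{-1/2}+\vartheta+r^{7/8}\big)\le C\vartheta^{3/8}(\vartheta/r)^3.
\]
Fix a small $\vartheta$ with $C\vartheta^{3/8}\le\vartheta^{1/4}/2$.

We need $\bar\omega\le\vartheta^{1/4}\eta_j(\vartheta/r)^3$ for $\tilde u_j$. Below a fixed small radius, this follows from \eqref{eq:rough}. Above that radius, it follows from $C^1$ convergence for large $j$. Finally, $2\eta_j^{1/3}<\vartheta(\vartheta^{1/4}\eta_j)^{1/6}$ for large $j$, and rescaling gives a $\vartheta\eta_j^2$-minimizer.
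\end{proof}

\begin{prop}\label{prop:front}
For every $\eta>0$ there are $\eps,\rho_0\in(0,1)$ with the following property. Let $u$ be an $\eps$-minimizer in $B_1$ with $d_{0,1}(K,\bK)\le\eps$. Then $K\cap B_{\rho_0}$ is a $C^1$ surface with boundary. Its boundary is the part in $B_{\rho_0}$ of a curve $\{(\gamma(y),y):y\in I_{\rho_0}\}$ with $|\gamma|\le\eta\rho_0$ and $|\gamma'|\le\eta$.
\end{prop}
\begin{proof}
Fix a small $\eta'$, and rescale by $\rho_0:=\sqrt\eps$. By Lemma~\ref{lem:limit}, if $\eps$ is small, then after changing sign and adding a constant, $u(\cdot+ye_3)$ is $\eta'$-flat for every $y\in I_2$.

Fix $y$ and iterate Proposition~\ref{prop:improve}. At each step, choose $s$ so that the new center lies in the original plane $\R^2\times\{y\}$. At step $i$, the center moves by at most $C\eta'\vartheta^{5i/4}$ and the frame turns by at most $C\eta'\vartheta^{i/4}$. The total rotation stays $O(\eta')$, so the choice of $s$ remains possible. We obtain a limit point $Z_y=(\gamma(y),y)$ with $|\gamma(y)|\le C\eta'$, and a limit half-plane $\bK_y$ whose edge passes through $Z_y$.

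For $0<\rho\le1$, consider the points of $B_{10\rho}(Z_y)$ whose distance to this edge lies between $\rho/100$ and $3\rho/2$. If $\eta'$ is small, then in this region $u$ has graph coordinates relative to $\bK_y$ with
\begin{equation}\label{eq:decay}
\text{scale-invariant $C^1$ norm at most }C\eta'\rho^{1/4}.
\end{equation}
In particular, the slice of $K$ at height $y$ is, in $D_1$, a graph of small slope over $\{x_1\le\gamma_1(y)\}$.

Let $\rho:=|y'-y|$ be small. The set $K$ has a half-plane as its tangent at $Z_{y'}$, so $Z_{y'}$ lies in none of the regions just described. Hence it is within $\rho/100$ of the edge of $\bK_y$. Compare \eqref{eq:decay} for $y$ and $y'$ at scale $\rho$. The graph determines the plane of each half-plane, and the jump of $u$ determines the distance to its edge. Thus $\bK_y$ and $\bK_{y'}$, and also their edges, are within $C\eta'\rho^{5/4}$ of each other in $B_{2\rho}(Z_y)$.

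It follows that $\gamma\in C^1$ with $|\gamma'|\le C\eta'$, and that $\bK_y$ depends continuously on $y$. By \eqref{eq:decay}, the tangent planes of $K$ extend continuously to the curve. Take $C\eta'\le\eta$ and scale back.
\end{proof}

\section{Examples}\label{sec:examples}
We say that a sphere $\Sigma$ \textbf{traps a front} of $u$ if the following hold. All points of $K\cap\Sigma$ but one are Plateau points. Near the remaining point, $K$ is a $C^1$ surface with boundary, and its boundary crosses $\Sigma$ transversally at that point. We first trap a front for a penalized problem, and then pass to $J_{\lambda,g}$.

Define a cone and, for large $R$, a model function on $B_{2R}$:
\[
\mathcal W:=\{(x,y):\sqrt3\,y<-\dist(x,\bS)\},\qquad
g_R:=\begin{cases}3\sqrt R&\text{in }\mathcal W,\\ U(x)&\text{elsewhere.}\end{cases}
\]
The jump set of $g_R$ is $\partial\mathcal W\cup(\bS\times[0,\infty))$. In $\{x_1<0\}$ it coincides with a cone $\mathbb Y$ whose spine is the $x_1$-axis. Away from $\bK$, the unit normal of $\partial\mathcal W$ has derivative $O(1/|x|)$. The front of the model is the positive $y$-axis, which crosses $\partial B_R$ only at $P_R:=(0,R)$. For $v\in SBV(B_{2R})$, put
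\[
\mathcal J_R(v):=E(v;B_{2R})+\big|\{v\ne g_R\}\setminus B_1(P_R)\big|.
\]

\begin{lem}\label{lem:force}
Let $R_j\to\infty$, let $v_j$ minimize $\mathcal J_{R_j}$, and put $P_j:=P_{R_j}$.
\begin{enumerate}[label=\textup{(\roman*)}]
\item If $Z_j\in\partial B_{R_j}$ and $|Z_j-P_j|\to\infty$, then $\int_{B_1(Z_j)}|\nabla v_j|^2\to0$.
\item After translating $P_j$ to the origin, $\nabla v_j\to\nabla U$ in $L^2_{\rm loc}$ and $\HH\llcorner S_{v_j}\rightharpoonup\HH\llcorner\bK$.
\end{enumerate}
\end{lem}
\begin{proof}
Write $g_j:=g_{R_j}$. All balls in this proof are centered at $Z_j$ in case (i), and at $P_j$ in case (ii). Fix $M>2$, and put $m(s):=|\{v_j\ne g_j\}\cap B_s\setminus B_1(P_j)|$. For almost every $s\in(1,M)$, the part of $\partial B_s$ where $v_j\ne g_j$ has area $m'(s)$. Replacing $v_j$ by $g_j$ in $B_s$ gives
\begin{equation}\label{eq:cut}
E(v_j;B_s)+m(s)\le E(g_j;B_s)+m'(s).
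\end{equation}
For the opposite comparison, let $z:=v_j$ in $B_s$ and $z:=g_j$ elsewhere.

\medskip\noindent\textbf{Step 1. Away from the pole.}
For large $j$, either $B_M\subset\mathcal W$ or $B_M$ is arbitrarily far from the $y$-axis. Thus $\nabla g_j\to0$ uniformly on $B_M$. The jump set divides $B_M$ into at most three sets $A_i$. The oscillation of $g_j$ on each of them tends to zero, and the gaps between its values on different sets tend to infinity.

We use a paired calibration \cite{LaM}. Let $\bn_{il}$ be the normal pointing from $A_i$ to $A_l$. There are constant vectors $\xi_i$ with
\[
|\xi_i-\xi_l|\le1,\qquad (\xi_i-\xi_l)\cdot\bn_{il}=1-o(1)\quad\text{on the interfaces.}
\]
Indeed, if $B_M$ meets $\bK$ and is not contained in $\mathcal W$, then the interfaces lie in a cone $\mathbb Y$, whose three normals sum to zero. Otherwise there is at most one interface, and its normal is nearly constant.

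By \eqref{eq:cut}, $\int_{B_M}|\nabla z|\le C_M$. By the coarea formula, each gap therefore contains a level $t$ with $\HH(B_M\cap\partial^*\{z>t\}\setminus S_z)=o(1)$. These levels define a partition $\{A_i'\}$ of $B_M$. It agrees with $\{A_i\}$ outside $B_s$, and its interfaces have total area at most $\HH(S_z\cap B_M)+o(1)$. By the divergence theorem, the sum of the integrals of $(\xi_i-\xi_l)\cdot\bn_{il}$ over the interfaces is the same for the two partitions. Consequently, uniformly in $s$,
\[
E(g_j;B_s)\le\HH(S_{v_j}\cap B_s)+m'(s)+o(1).
\]
Put $\mathsf D_j:=\int_{B_1}|\nabla v_j|^2$, which is bounded by \eqref{eq:cut}. Adding \eqref{eq:cut} to the last inequality gives
\[
\mathsf D_j+m(s)\le2m'(s)+o(1).
\]
Integrating over $(1,M)$, we obtain $\limsup_j\mathsf D_j\le CM^3e^{-M/2}$. Let $M\to\infty$.

\medskip\noindent\textbf{Step 2. At the pole.}
Here $g_j=U$ on $B_M$ for large $j$. Apply (R5) to the slices of $z$ and use \eqref{eq:slice}. If $\tau_j$ denotes the tilt of $v_j$, we get
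\[
E(U;B_s)+\tau_j(B_s)\le E(v_j;B_s)+m'(s).
\]
With \eqref{eq:cut}, this gives $\tau_j(B_s)+m(s)\le2m'(s)$. As in Step~1, $\tau_j(B_s)+m(s)\to0$ for every fixed $s$. Then \eqref{eq:cut}, at radii slightly larger than $s$ where $m'$ is small, gives
\begin{equation}\label{eq:pole}
\limsup_jE(v_j;B_s)\le E(U;B_s)\qquad(s>1).
\end{equation}
Outside $B_1$, we have $v_j\to U$ in measure. Since $\tau_j\to0$, both $\int|\partial_yv_j|$ and $\int_{S_{v_j}}|\bn_y|$ tend to zero locally. So $v_j$ has no jump and small oscillation on most vertical segments in $B_2$, and $v_j\to U$ in measure on $B_1$ as well. Lower semicontinuity of both terms of $E$, together with \eqref{eq:pole}, proves (ii).
\end{proof}

\begin{prop}\label{prop:example}
There are $\lambda>0$ and $g_*\in L^\infty(B_1)$ such that $J_{\lambda,g_*}$ has a unique minimizer, and $\partial B_{1/2}$ traps a front of it.
\end{prop}
\begin{proof}
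\noindent\textbf{Step 1. Approximation of the penalty.}
For $\eps>0$, put
\[
\Psi(Z,s):=\mathbf 1_{B_{2R}\setminus B_1(P_R)}(Z)\min\{1,\eps^{-2}(s-g_R(Z))^2\}.
\]
The functionals $\mathcal J_{R,\eps}(v):=E(v;B_{2R})+\int\Psi(Z,v)$ increase to $\mathcal J_R$ as $\eps\downarrow0$. They have minimizers bounded by $3\sqrt R$. By compactness and lower semicontinuity, these subconverge to a minimizer of $\mathcal J_R$, and the minimum values converge. Each of the three terms is lower semicontinuous, so each converges separately. Hence the gradients converge in $L^2$, and the area measures converge weakly.

Take $R_j\to\infty$. We can thus choose $\eps_j$ and minimizers $u_j$ of $\mathcal J_{R_j,\eps_j}$ that satisfy both conclusions of Lemma~\ref{lem:force}. They satisfy \eqref{M1} with $\Lambda=1$, and they are $0$-minimizers in $B_1(P_j)$.

\medskip\noindent\textbf{Step 2. The sphere traps a front.}
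By Lemma~\ref{lem:force}(ii) and (R1), $K_j-P_j\to\bK$. Apply Proposition~\ref{prop:front} in $B_1(P_j)$ with $\eta=1/10$. For a fixed $\rho_0$ and large $j$, the set $K_j\cap B_{\rho_0}(P_j)$ is a $C^1$ surface whose boundary crosses $\partial B_{R_j}$ exactly once, transversally.

Suppose that, along a subsequence, there are points $Z_j\in K_j\cap\partial B_{R_j}\setminus B_{\rho_0}(P_j)$ that are not Plateau points. We may assume that either $|Z_j-P_j|\to\infty$, or $Z_j-P_j$ converges to a point of $\{y=0\}$ off the axis. In both cases, Lemma~\ref{lem:force} gives
\[
\limsup_j\rho^{-2}\int_{B_\rho(Z_j)}|\nabla u_j|^2\le C_{\rho_0}\rho
\]
for small $\rho$. This contradicts Lemma~\ref{lem:plateau}(i). So $\partial B_{R_j}$ traps a front of $u_j$ for large $j$. Fix such a $j$ and drop the index.

\medskip\noindent\textbf{Step 3. The quadratic fidelity term.}
Put
\[
A:=\{|u-g_R|<\eps\}\setminus B_1(P_R),\qquad \lambda:=2\eps^{-2},\qquad g_*:=u+\tfrac12\mathbf 1_A(g_R-u).
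\]
Off $A$, the function $\Psi(Z,\cdot)$ attains its maximum at $u(Z)$. On $A$, it lies below the parabola $\eps^{-2}(s-g_R)^2$ and touches it at $u(Z)$. Hence, for all $s$,
\begin{align*}
\Psi(Z,s)-\Psi(Z,u)&\le\eps^{-2}\mathbf 1_A\big((s-u)^2+2(s-u)(u-g_R)\big)\\
&\le\lambda(s-g_*)^2-\lambda(u-g_*)^2-\eps^{-2}(s-u)^2.
\end{align*}
Since $u$ minimizes $\mathcal J_{R,\eps}$, every $v\in SBV(B_{2R})$ satisfies
\[
E(v;B_{2R})+\lambda\int(v-g_*)^2\ge E(u;B_{2R})+\lambda\int(u-g_*)^2+\eps^{-2}\int(v-u)^2.
\]
Rescale by $2R$. This replaces $B_{2R}$ by $B_1$ and $\lambda$ by $4R^2\lambda$.
\end{proof}

\begin{proof}[Proof of Theorem~\ref{thm:main}]
\noindent\textbf{Step 1. Trapping is stable.}
Let $\lambda$, $g_*$ and the minimizer $u$ be as in Proposition~\ref{prop:example}, and put $\Sigma:=\partial B_{1/2}$. Suppose that $g_i\to g_*$ in $L^2$ with $\|g_i\|_\infty\le\|g_*\|_\infty+1$, and let $u_i$ minimize $J_{\lambda,g_i}$. These are $\Lambda$-minimizers with a common $\Lambda$. By uniqueness, $u_i\to u$, and the minimum values converge. As before, the area measures converge, so (R1) gives $K_i\to K$ locally in the Hausdorff sense.

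We claim that $\Sigma$ traps a front of $u_i$ for large $i$. Consider $Z\in\Sigma$. If $Z\notin K$, then a fixed ball about $Z$ eventually misses $K_i$. If $Z$ is a Plateau point, then Lemma~\ref{lem:plateau}(ii) and (R3) give a fixed ball about $Z$ in which $K_i$ eventually consists of Plateau points. At the remaining point, $K$ has a tangent half-plane whose edge is transversal to $\Sigma$. Apply Proposition~\ref{prop:front} to $u_i$ at a fixed small scale, with $\eta$ small compared with the angle of crossing. In a fixed ball about $Z$, the set $K_i$ is then a $C^1$ surface whose boundary crosses $\Sigma$ exactly once, transversally. A finite covering of $\Sigma$ proves the claim.

Thus $\Sigma$ traps a front of every minimizer of $J_{\lambda,g}$, provided that $\|g\|_\infty\le\|g_*\|_\infty+1$ and $\|g-g_*\|_{L^2}$ is small. Take for $g_0$ a mollification of $g_*$, and then take $\delta$ small.

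\medskip\noindent\textbf{Step 2. The front has nowhere to end.}
Let $u$ now be a minimizer for such a $g$. Suppose that every point of $K\cap B_{1/2}$ has a neighborhood in $K$ homeomorphic to an open subset of a standard cone. This also holds at points of $K\cap\Sigma$. Let $F$ be the set of $Z\in K\cap\overline B_{1/2}$ at which the local homology group $H_2(K,K\setminus\{Z\})$ vanishes.

In a standard cone, this group vanishes exactly on the edge of a half-plane. Hence $F$ is closed, and $F\cap B_{1/2}$ is a one-dimensional manifold without boundary. Since $\Sigma$ traps a front, $F$ is a compact one-dimensional manifold with exactly one boundary point. No such manifold exists. Therefore some $Z\in K\cap B_{1/2}$ satisfies (i).

Let $\eps_*$ be the smaller of $\eps_1/2$ and the constant $\eps$ of Proposition~\ref{prop:front} for $\eta=1$. Suppose that $\Lambda\rho\le\eps_*$, $\rho<1/2$, and $d_{Z,\rho}(K,\bC)\le\eps_*$ for a standard cone $\bC$ centered at $Z$. Then (R3) or Proposition~\ref{prop:front} contradicts (i). This proves (ii).
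\end{proof}

\begin{proof}[Proof of Corollary~\ref{cor:main}]
By (R4), a sequence of rescalings at the point $Z$ of Theorem~\ref{thm:main} converges to a global minimizer $(u,K)$ with $0\in K$. Suppose that $d_{0,\rho}(K,\bC)<\eps_*/2$ for a standard cone centered at $0$. Then the rescaled sets eventually satisfy $d_{0,\rho/2}(K_j,\bC)<\eps_*$, contrary to Theorem~\ref{thm:main}(ii). The same argument bounds the distance from below for every blow-up of $K$ at $0$ and every blow-down. Finally, a standard cone containing $0$ agrees near $0$ with one centered at $0$. Hence none of these sets is a standard cone.
\end{proof}

\begin{thebibliography}{99}\small
\bibitem{AFP} L.~Ambrosio, N.~Fusco, D.~Pallara, \emph{Functions of bounded variation and free discontinuity problems}, Oxford University Press, 2000.
\bibitem{AM} J.~Andersson, H.~Mikayelyan, Regularity up to the crack-tip for the Mumford--Shah problem, arXiv:1512.05094.
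\bibitem{Bo} A.~Bonnet, On the regularity of edges in image segmentation, \emph{Ann. Inst. H. Poincar\'e Anal. Non Lin\'eaire} 13 (1996).
\bibitem{BD} A.~Bonnet, G.~David, Cracktip is a global Mumford--Shah minimizer, \emph{Ast\'erisque} 274 (2001).
\bibitem{Da1} G.~David, \emph{Singular sets of minimizers for the Mumford--Shah functional}, Progr. Math. 233, Birkh\"auser, 2005.
\bibitem{Da2} G.~David, H\"older regularity of two-dimensional almost-minimal sets in $\R^n$, \emph{Ann. Fac. Sci. Toulouse Math.} 18 (2009).
\bibitem{De} F.~Deangelis, Solution of the Mumford--Shah conjecture, arXiv:2609.26732.
\bibitem{DDF} F.~Deangelis, C.~De~Lellis, M.~Focardi, A remark on the global minimality of the cracktip, arXiv:2610.33900.
\bibitem{DF} C.~De~Lellis, M.~Focardi, \emph{The regularity theory for the Mumford--Shah functional on the plane}, EMS Press, 2025.
\bibitem{DFG} C.~De~Lellis, M.~Focardi, S.~Ghinassi, Endpoint regularity for 2d Mumford--Shah minimizers: on a theorem of Andersson and Mikayelyan, \emph{J. Math. Pures Appl.} 155 (2021).
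\bibitem{FH} H.~Fang, Y.~Han, Uniqueness of tangent flows in mean curvature flow (II): cylinders over smooth minimal cones, arXiv:2611.36928.
\bibitem{Ko} V.~A.~Kondrat'ev, Boundary value problems for elliptic equations in domains with conical or angular points, \emph{Trudy Moskov. Mat. Obshch.} 16 (1967).
\bibitem{LaM} G.~Lawlor, F.~Morgan, Paired calibrations applied to soap films, immiscible fluids, and surfaces or networks minimizing other norms, \emph{Pacific J. Math.} 166 (1994).
\bibitem{Le1} A.~Lemenant, On the homogeneity of global minimizers for the Mumford--Shah functional when $K$ is a smooth cone, \emph{Rend. Semin. Mat. Univ. Padova} 122 (2009).
\bibitem{Le2} A.~Lemenant, Regularity of the singular set for Mumford--Shah minimizers in $\R^3$ near a minimal cone, \emph{Ann. Sc. Norm. Super. Pisa Cl. Sci.} 10 (2011).
\bibitem{Le3} A.~Lemenant, A rigidity result for global Mumford--Shah minimizers in dimension three, \emph{J. Math. Pures Appl.} 103 (2015).
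\bibitem{Le4} A.~Lemenant, A selective review on Mumford--Shah minimizers, \emph{Boll. Unione Mat. Ital.} 9 (2016).
\bibitem{LM} A.~Lemenant, H.~Mikayelyan, Stationarity of the crack-front for the Mumford--Shah problem in 3D, arXiv:1710.08711.
\bibitem{Me} B.~Merlet, Numerical study of a new global minimizer for the Mumford--Shah functional in $\R^3$, \emph{ESAIM Control Optim. Calc. Var.} 13 (2007).
\bibitem{MS} D.~Mumford, J.~Shah, Optimal approximations by piecewise smooth functions and associated variational problems, \emph{Comm. Pure Appl. Math.} 42 (1989).
\bibitem{OA} OpenAI, Interior regularity of planar Mumford--Shah minimizers, preprint (2026), github.com/openai/math.
\bibitem{Si} L.~Simon, Cylindrical tangent cones and the singular set of minimal submanifolds, \emph{J. Differential Geom.} 38 (1993).
\end{thebibliography}
\end{document}
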